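# Milnor $K_3$ of Hilbert modular surfaces

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction. 1. Steinberg relations among Borcherds products. 2. Constructing $K_3$-classes. 3. The regulator as a theta lift. 4. Regulator periods and the Asai $L$-value.

## Introduction

In the paper that states his conjectures, Beilinson [Be] showed that $L(f,2)$, for $f$ a newform of weight two, is computed by the regulator of a sum of symbols of modular units. One dimension up, the objects are sums of symbols $\{f_1,f_2,f_3\}$ on a smooth surface $S/\mathbb Q$. If the tame symbols of such a sum vanish, it completes to a class in $H^3_{\mathcal M}(S,\mathbb Q(3))=CH^3(S,3)_{\mathbb Q}$. Its regulator in $H^2(S(\mathbb C),\mathbb R)$ is given [Go] by

$$r\{f_1,f_2,f_3\}=\sum_{\rm cyclic}\log|f_1|\left(\tfrac13\,d\log|f_2|\wedge d\log|f_3|-d\arg f_2\wedge d\arg f_3\right).\tag{0.1}$$

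Doran and Kerr [DK] obtain such classes on $K3$ pencils from "tempered" Laurent polynomials. They find Dirichlet $L$-values as regulators on degenerate fibers, and they ask about $K_3$-classes that are not Eisenstein symbols. Two questions lie behind their work.

**Question 1.** *Where do tempered symbols come from on a surface with no toric coordinates and no nonconstant units?*

**Question 2.** *Do their regulators compute $L(H^2(S),3)$?*

We answer both for Hilbert modular surfaces. Let $k$ be a real quadratic field of discriminant $D$, with conjugation $c$. Let $\Pi$ be a cuspidal representation of $PGL_2(\mathbb A_k)$ of parallel weight two, with conductor $\mathfrak n$ and Hecke field $E$. Let $S/\mathbb Q$ be the Shimura surface of $\mathrm{Res}_{k/\mathbb Q}PGL_2$ at a neat level contained in $K_0(\mathfrak n)$.

The newvectors of $\Pi$ span a rank-four subspace of the cuspidal part of $H^2(S(\mathbb C),E)$. Its $L$-function is the Asai $L$-function $L(\mathrm{As}\,\Pi,s)$, with functional equation $s\leftrightarrow3-s$. The part $B^+$ fixed by complex conjugation on $S(\mathbb C)$ has rank two. Choose a basis $\omega_1,\omega_2$ of $B^+$.

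**Theorem 0.1.** *Assume that $\Pi$ has no complex multiplication and that $\Pi^c$ is not a twist of $\Pi$. Then there are $\alpha_1,\alpha_2\in H^3_{\mathcal M}(S,\mathbb Q(3))$ such that, for every $\sigma:E\to\mathbb R$,*

$$\det\left(\int_{S(\mathbb C)}r(\alpha_i)\wedge\sigma\omega_j\right)=\frac{\sqrt D}{\pi^2}\,L(\mathrm{As}\,\Pi^\sigma,3).$$

*In particular the image of the regulator spans $B^+\otimes_{\mathbb Q}\mathbb R$.*

This is the formula predicted by Beilinson's conjecture at $s=3$, which corresponds to a double zero at $s=0$. By [FLS], the theorem applies to every elliptic curve over a real quadratic field that is not a $\mathbb Q$-curve.

The closest earlier results are those of Ramakrishnan [Ra] and Kings [Ki]. They treat $s=2$ and its higher-weight analogues, where a single class, pushed forward from a modular curve, is enough. We know of no earlier result at $s=3$ for these motives. See [ABH] for recent work, largely numerical, on another rank-two case.

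Our classes are sums of symbols of Borcherds products. Ma [Ma] set up a formalism for such symbols, proposed applying it to Beilinson's conjecture, and asked which Steinberg relations they satisfy. In §1 we obtain such relations from Siegel modular forms of genus two.

In §2 we start from a class in the coherent $H^3$ of the Siegel variety of genus three and move it onto the locus of products of three elliptic curves. There it becomes a sum of symbols, which is tempered by §1. In §3 we show that the regulator of this sum is a theta lift of the original class.

Serre duality pairs coherent $H^3$ with itself, and this is where the determinant comes from. In §4 we evaluate that pairing by the Rallis inner product formula. Theta lifts of genus two were related to $K_1$-regulators by Garcia [Ga1]. A link between coherent and motivic cohomology is conjectured in [HP].

Two parts of Beilinson's conjecture are not addressed. We give no upper bound for the rank of $H^3_{\mathcal M}$, and we do not show that $\alpha_1,\alpha_2$ extend to an integral model. The second condition is expected to be empty unless an Euler factor has a pole at $s=0$. In particular it should be empty when $\mathfrak n=1$.

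Multiplicative groups and $K$-groups are tensored with $\mathbb Q$ throughout.

## 1. Steinberg relations among Borcherds products

### 1.1. Normalizing the products

Let $V$ be a rational quadratic space of signature $(n,2)$, $n\ge1$, with $Q(x)=\frac12(x,x)$. Let $\mathbb D=\mathbb D^+\sqcup\mathbb D^-$ be the space of lines $\mathbb Cw\subset V_{\mathbb C}$ with $(w,w)=0$ and $(w,\bar w)<0$. Put $h=4\pi/|(w,\bar w)|$. Write $\mathfrak H_r$ for the Siegel half-space, and $\mathcal S_r(V)$ for the Schwartz space of $V(\mathbb A_f)^r$ with its Weil representation.

An *input* is a weakly holomorphic form $F:\mathfrak H_1\to\mathcal S_1(V)$ of weight $1-\frac n2$ for $Mp_2(\mathbb Z)$, with rational Fourier coefficients. Inputs form a $\mathbb Q$-vector space $U(V)$, which spans the corresponding complex space [McG]. For $x\in V$, let $c_F(x)$ be the coefficient of $q^{-Q(x)}$ in $F(\tau)(x)$. If $V=W\oplus\Lambda$ with $\Lambda$ positive definite, define $F_W\in U(W)$ by

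$$F_W(\tau)(x)=\sum_{v\in\Lambda}F(\tau)(x+v)\,q^{Q(v)}.$$

Borcherds [Bo, Thm. 13.3] attaches to $F$ a meromorphic modular form $\Psi_F(w)$ of weight $c_F(0)/2$, with divisor $\frac12\sum_{x\ne0}c_F(x)\,x^\perp$. Writing $y=\operatorname{Im}\tau$, it satisfies

$$\log|\Psi_F|=-\frac14\int^{\rm reg}\sum_{x\in V}F(\tau)(x)\,q^{Q(x)}e^{-hy|(x,w)|^2}\,\frac{d\!\operatorname{Re}\tau\,dy}{y}+\frac{c_F(0)}4\bigl(\log h-\Gamma'(1)\bigr).\tag{1.1}$$

Its *quasi-pullback* to $W$ is the restriction of $\Psi_F/\prod_{0\ne v\in\Lambda}(v,w)^{c_F(v)/2}$. Formula (1.1) leaves a phase undetermined, and phases matter in $K_2$. We now fix them (compare [HM]).

**Lemma 1.1.** *Let $V_0\subset V$ be nondegenerate and indefinite, of dimension at least $5$. A linear form on $U(V)$ invariant under $Spin(V_0)(\mathbb Q)$ is invariant under $O(V_0)(\mathbb A_f)$.*

*Proof.* Averaging over $Mp_2(\mathbb Z)$ makes $U(V)_{\mathbb C}$ a direct summand of $\{\text{scalar forms}\}\otimes\mathcal S_1(V)$. So it suffices to treat distributions on $V_0(\mathbb A_f)$.

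By strong approximation, such a distribution is invariant under each $Spin(V_0)(\mathbb Q_\ell)$. The image of this group is normal of finite index in $O(V_0)(\mathbb Q_\ell)$. It has the same orbits, because every stabilizer contains the orthogonal group of a nondegenerate ternary space. Hence the two groups have the same invariant distributions [BZ, §6]. $\square$

**Proposition 1.2.** *The $\Psi_F$ can be chosen, linearly in $F$ and for all $V$ at once, so that:*

*(a) for every isometric embedding $W\to V$ of such spaces, the quasi-pullback of $\Psi_F$ is $\Psi_{F_W}$;*

*(b) if $F(\tau)(0)=0$, then $(w,g)\mapsto\Psi_{gF}(w)$ is a rational function, defined over $\mathbb Q$, on the Shimura variety of $SO(V)$.*

*Proof.* Suppose first that $\dim V\ge7$. At each isotropic $e\in V$, the form $\Psi_F$ has a product expansion. Require the constant in front of it to be real. This condition does not depend on the Weyl chamber, and it gives $\Psi_F(\bar w)=\overline{\Psi_F(w)}$.

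Let $e,e'$ be isotropic with $(e,e')\neq0$, and let $\rho(F)$ be the ratio of the two normalizations on $\mathbb D^+$. For $\gamma\in O(\langle e,e'\rangle^\perp)(\mathbb Q)$ we have $\rho(\gamma F)=\rho(F)^{\pm1}$, according as $\gamma$ preserves or swaps $\mathbb D^\pm$. Lemma 1.1 forces $\rho=1$. So the normalization is independent of $e$.

If also $\dim W\ge7$, the two sides of (a) have the same absolute value. This follows from (1.1) and $\int_1^\infty e^{-ay}dy/y=-\log a+\Gamma'(1)+o(1)$ as $a\to0$. To compare phases, take $e\in W$. A factor of the product that becomes constant, or is divided out, contributes a real number times a root of unity. This proves (a) in large dimension.

For general $V$ we use Borcherds's embedding trick. Choose Niemeier lattices $N_1,N_2\subset\mathbb Q^{24}$ with $\theta_{N_1}-\theta_{N_2}=a\Delta$ and $a\ne0$. Put $F_0=(1_{N_1}-1_{N_2})/a\Delta$. Define $\Psi_F$ as the quasi-pullback of $\Psi_{F\otimes F_0}$ from $\tilde V=V\oplus\mathbb Q^{24}$. Quasi-pullback is transitive, so (a) holds in general.

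For (b), let $G\in U(\tilde V)$ and $\sigma\in\mathrm{Aut}(\mathbb C)$. The tautological bundle and the special divisors are defined over $\mathbb Q$. So $\sigma\Psi_G/\Psi_G$ is locally constant on the Shimura variety of $SO(\tilde V)$, by Koecher's principle.

Its value on the identity component is linear in $G$ and $Spin(\tilde V)(\mathbb Q)$-invariant. By Lemma 1.1 it is $O(\tilde V)(\mathbb A_f)$-invariant. As $N_1$ and $N_2$ lie in one genus, this value is $1$ for $F\otimes F_0$ and its translates. Finally, when $F(\tau)(0)=0$, the quasi-pullback to $V$ is an ordinary restriction. $\square$

For inputs with $c_{F_i}(0)=0$ we write $\{F_1\wedge\dots\wedge F_r\}=\{\Psi_{F_1},\dots,\Psi_{F_r}\}$, and extend linearly.

### 1.2. A universal relation

Let $M=II_{1,1}^2\oplus E_8\oplus D_4$, of signature $(14,2)$. Let $e_1,e_2,e_3$ be the characteristic functions of the nonzero classes of $M^\vee/M$. Then $F_{ab}=(e_a-e_b)/\sqrt\Delta$ is an input.

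The product $\Psi_{ab}$ attached to $F_{ab}$ has weight $0$ and divisor $Z_a-Z_b$. Here $Z_a$ is the reduced sum of the $x^\perp$ with $x$ in class $a$ and $Q(x)=\frac12$. Products with these divisors appear in [CMW, App. A], and the next lemma is probably known.

**Lemma 1.3.** *The functions $\Psi_{13},\Psi_{23}$ have representatives on $\mathbb D^+$ with $\Psi_{13}+\Psi_{23}=1$.*

*Proof.* The stable group $\widetilde{SO}{}^+(M)$ has no nontrivial character, and it is transitive on the components of each $Z_a$ [GHS, Thm. 1.7, Prop. 3.3].

Reflection in a component of $Z_1$ swaps the classes $2$ and $3$, so it inverts $\Psi_{23}$. Hence $\Psi_{23}$ is a root of unity on $Z_1$, and we may take it to be $1$ there. Likewise we take $\Psi_{13}=1$ on $Z_2$.

Now $(1-\Psi_{23})/\Psi_{13}$ is holomorphic, hence constant by Koecher's principle. It equals $1$ on $Z_2$. $\square$

### 1.3. Relations from genus two

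Igusa's form $\chi_5$ transforms by the sign character of $Sp_4(\mathbb F_2)\cong\mathfrak S_6$. It vanishes simply along the translates of $\tau_{12}=0$. Its leading coefficient there is a nonzero multiple of $\sqrt{\Delta(\tau_1)\Delta(\tau_2)}$.

**Theorem 1.4.** *Let $W$ have signature $(1,2)$. Let $\Phi:\mathfrak H_2\to\mathcal S_2(W)$ be a meromorphic form of weight $\frac32$ for $Mp_4(\mathbb Z)$ such that $\chi_5\Phi$ is a cusp form. Then the residue of $\Phi$ along $\tau_{12}=0$ is a complex linear combination of terms $F\wedge F'$, where $\Psi_F$ and $\Psi_{F'}$ have weight $0$ and $\Psi_F+\Psi_{F'}=1$. In particular $\{\operatorname{Res}\Phi\}=0$.*

*Proof.* By Hasse–Minkowski, $M_{\mathbb Q}=W\oplus\Lambda$ with $\Lambda$ positive definite of dimension $13$.

*Step 1. Every scalar cusp form of genus two, weight $\frac{13}2$ and congruence level is a theta series $\sum_{v\in\Lambda^2}\varphi(v)q^{Q(v)}$, with $\varphi\in\mathcal S_2(\Lambda)$.* (For a genus-one version, see [Mu].)

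Since $13>10$, the Rallis inner product formula for lifts from $Mp_4$ to $O(\Lambda)$ is an absolutely convergent product of local integrals [Li]. At the finite places these are not identically zero, because the Witt index of $\Lambda_\ell$ is at least $4$, so the pair is in the stable range [Li]. The real one is nonzero because the Gaussian generates the holomorphic discrete series of weight $\frac{13}2$. So the theta series project onto the space of cusp forms.

Modulo cusp forms, the Siegel operator embeds the theta series in an induced representation with exponent $\frac92$. No unitary representation has such a Satake exponent. Hence the cuspidal theta series already give all cusp forms.

*Step 2. The sign-isotypic part of $\mathcal S_2(M_{\mathbb Q})$ under $Sp_4(\hat{\mathbb Z})$ is spanned by the $O(M)(\mathbb A_f)$-translates of $\varphi_M=(e_1-e_3)\wedge(e_2-e_3)$.*

The vector $\varphi_M$ spans the line in $\mathbb C[(M^\vee/M)^2]$ on which permutations of the three classes act by their sign. So $Sp_4(\mathbb Z)$ acts on it by a character. This character is $-1$ on $\tau_1\mapsto\tau_1+1$, so it is the sign character.

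At odd $\ell$ the assertion is Howe's lemma: the $Sp_4(\mathbb Z_\ell)$-invariants are generated by the characteristic function of $M_\ell^2$ [MVW, Ch. 5].

At $2$, the sign character is cuspidal, since each unipotent radical contains a transvection. It therefore induces an irreducible supercuspidal representation of $Sp_4(\mathbb Q_2)$. The isotypic part is the big theta lift of this representation, and big theta lifts of supercuspidals are irreducible [Ku].

*Step 3.* By Step 1, $\chi_5\Phi$ is the theta contraction over $\Lambda$ of some $\varphi\in\mathcal S_2(M_{\mathbb Q})$. After averaging, $\varphi$ is sign-isotypic. By Step 2, $\operatorname{Res}\Phi$ is a combination of the elements $(gF_{13})_W\wedge(gF_{23})_W$ with $g\in O(M)(\mathbb A_f)$. Each lattice $gM$ is isometric to $M$.

If $\mathbb D_W$ lies in none of the divisors $Z_a$ of $gM$, apply Lemma 1.3 and Proposition 1.2(a). Otherwise some reflection fixing $W$ swaps two classes $b,b'$. Then $(gF_{bb'})_W=0$, and the element vanishes. $\square$

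## 2. Constructing $K_3$-classes

### 2.1. Orthogonal data

From now on $V=\{x\in M_2(k):{}^tx^c=x\}$ with $Q=\det$. It has signature $(2,2)$, and

$$H:=SO(V)=\{g\in GL_2(k):\det g\in\mathbb Q^\times\}/\mathbb Q^\times .$$

Let $X$ be the Shimura surface of $V$, at a level as deep as needed. It has a finite étale map to $S$ over $\mathbb Q$. Everything in §§2–3 applies equally to $V'=(V,-Q)$, and objects attached to $V'$ carry a prime.

Let $L^0\subset V$ be the lattice of integral matrices. Fix an odd prime $p$, inert in $k$ and prime to $\mathfrak n$. For $L=mL^0$, let $\mathcal S^-$ be the space of functions on $(L^\vee/L)^3$ that transform by $\det$ under $O(L^0_p)$. The integer $m$ will be chosen in §4.

**Lemma 2.1.** *A function on $V_p^3$ that transforms by $\det$ under $O(L_p^0)$ vanishes on linearly dependent triples.*

*Proof.* Such a triple is orthogonal to a saturated rank-two sublattice of $L^0_p$. This sublattice is not totally isotropic modulo $p$, because $p$ is inert. So it contains a vector of unit norm, and the reflection in that vector fixes the triple. $\square$

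Let $A=\Gamma(N)\backslash\mathfrak H_3$ with $N$ sufficiently divisible. Let $\bar A$ be a smooth projective toroidal compactification, and $\lambda$ the Hodge line bundle. Put

$$\mathcal C=\bigl(H^3(\bar A,K_{\bar A}\otimes\lambda^{-2})\otimes\mathcal S^-\bigr)^{Sp_6(\mathbb Z/N)}.$$

The group $\mathrm{Aut}(\mathbb C)$ acts on the cohomology through $q$-expansions, and on $\mathcal S_3(V)$ through values. In both cases it conjugates the symplectic action by the same diagonal similitude. So $\mathcal C$ has a $\mathbb Q$-structure.

We represent classes by $(0,3)$-forms of weight $2$ on $\mathfrak H_3$. The Weil representations of $V$ and $V'$ are dual under summation over $(L^\vee/L)^3$. This gives a pairing of $\mathcal C$ with $\mathcal C'$,

$$\langle\eta,\eta'\rangle=\int_A\eta\wedge\eta'\wedge d\tau,\qquad d\tau=\textstyle\bigwedge_{i\le j}d\tau_{ij}.$$

It is rational, because the factor $(2\pi i)^6$ in $\bigwedge d\log q_{ij}$ cancels the factor $(2\pi i)^{-6}$ in the trace map.

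### 2.2. Moving a class to products of elliptic curves

Let $Z\subset A$ be the locus of products of three elliptic curves. It is a disjoint union of copies of $Y(N)^3$.

**Proposition 2.2.** *The restriction to $A$ of any class in $H^3(\bar A,K\otimes\lambda^{-2})$ is the Gysin image of a section $F\,d\log q_1\wedge d\log q_2\wedge d\log q_3$ of $K_Z\otimes\lambda^{-2}$, with $F=O(|q_1q_2q_3|^{-1/3})$ at the cusps.*

We use the following consequence of Hodge theory for cyclic covers and Artin vanishing [EV, §§3–6].

> $(*)$ Let $T$ be smooth and projective, and let $D_T$ be a normal crossing divisor with affine complement. Let $P$ be a $\mathbb Q$-divisor supported on $D_T$, and $\mathcal L$ a line bundle with $P-\mathcal L$ semiample. Then $H^i(T,K_T+D_T+\lfloor P\rfloor-\mathcal L)=0$ for $i>0$.

*Proof of the proposition.* Let $\mathcal M$ be the moduli space of genus-three curves of compact type with level $N$ structure. The Torelli map $\mathcal M\to A$ is proper and generically finite. Let $\mathcal B\subset\mathcal M$ be the union of the hyperelliptic divisor and $\delta_1$. It has normal crossings.

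Its open strata of codimension at most two are finite covers of the following affine spaces (compare [FL]):

- in codimension $0$, the space of smooth plane quartics;
- in codimension $1$, the smooth hyperelliptic locus, and $M_{1,1}\times(M_{2,1}\smallsetminus\mathcal W)$, where $\mathcal W$ is the Weierstrass divisor;
- in codimension $2$, $M_{1,1}\times\mathcal W$, and $M_{1,1}^2\times(M_{1,2}\smallsetminus\{2\text{-torsion}\})$.

The codimension-three strata consist of hyperelliptic chains of three elliptic curves, and of rational curves with three elliptic tails. They are finite étale over $Z$.

In $\overline M_3$, the closed hyperelliptic divisor is locally either transverse to the boundary strata or given by $t_1=t_2$, where $t_1,t_2$ smooth a pair of conjugate nodes. So a toroidal modification along $\delta_0$ gives a smooth compactification $\overline{\mathcal M}$ in which $\overline{\mathcal B}$ and the boundary together have normal crossings.

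For a boundary component, let $d$ and $e$ be its multiplicities in the pullbacks of $\delta_0$ and of the hyperelliptic divisor $\mathrm{Hyp}$. The local equation gives $e\le d/2$.

We have $\mathrm{Hyp}+3\delta_1+\delta_0\sim9\lambda$ on $\overline M_3$, and $\delta_0+2\delta_1\sim10\lambda$ on $\overline M_2$, and $\delta_0\sim12\lambda$ in genus one. On the hyperelliptic locus, $\delta_0=\xi_0+2\xi_1$ and $3\xi_0+8\xi_1+8\delta_1\sim28\lambda$ [CH]. For each closed stratum $T$ of $\overline{\mathcal B}$, define $P_T$ by pullback as follows.

| $T$ | $P_T$ | boundary coefficient |
|---|---|---|
| $\overline{\mathcal M}$ | $\frac29(\mathrm{Hyp}+3\delta_1+\delta_0)$ | $\frac29(d+e)$ |
| hyperelliptic divisor | $\frac1{12}(3\xi_0+8\xi_1+8\delta_1)$ | $\frac d4+\frac e6$ |
| contained in $\delta_1$ | $\frac13\delta_0$, plus $\frac23\delta_1$ from the genus-two factor if there is one | $\frac d3$ |

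In each case $P_T-2\lambda$ is semiample, and the coefficients along $\overline{\mathcal B}$ are less than $1$. The boundary coefficients weakly increase down the table, since $e\le d/2$.

Let $D_T$ be cut out by the boundary and the other components of $\overline{\mathcal B}$. Residue maps then make the sheaves

$$\mathcal K^j=\bigoplus_{\operatorname{codim}T=j}\mathcal O_T(K_T+D_T+\lfloor P_T\rfloor-2\lambda),\qquad0\le j\le3,$$

into a complex. There is a map $K_{\overline{\mathcal M}}\otimes\lambda^{-2}\to\mathcal K^\bullet$, and it is a quasi-isomorphism over $\mathcal M$. By $(*)$, the map $H^0(\mathcal K^3)\to\mathbb H^3(\mathcal K^\bullet)$ is onto.

Our class pulls back to $\overline{\mathcal M}$, because the cohomology of $K\otimes\lambda^{-2}$ is unchanged by blowing up. Over $\mathcal M$ it is therefore the Gysin image of a section of $\mathcal K^3$. Taking the trace to $A$ proves the proposition. The bound on $F$ comes from $P_T=\frac13\delta_0$. $\square$

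### 2.3. Completing the symbol

Let $\eta\in\mathcal C$ be rational. By averaging and linear algebra, we may take the section $F$ of Proposition 2.2 to be invariant and rational. It has weight $0$ in each variable and is alternating, so $F\in\bigwedge^3U(V)$.

By Lemma 2.1, $F$ involves only inputs that vanish at $0$. So $\{F\}\in K_3^M(\mathbb Q(X))$ is defined, by Proposition 1.2(b).

**Theorem 2.3.** *The symbol $\{F\}$ extends from the complement of the special divisors to a class $\alpha(\eta)\in H^3_{\mathcal M}(X,\mathbb Q(3))$.*

*Proof.* We have $H^0_{\mathcal M}(\text{point},\mathbb Q(1))=0$. So by localization it suffices to show that the tame symbols vanish. We check this over $\mathbb C$ on the identity component. For the other components, replace $\mathcal S^-$ by a translate.

Let $x\in V$ with $Q(x)>0$, and put $W=x^\perp$. Contract $F$ with the functional $c_\bullet(x)$ and apply $(\cdot)_W$ to the other two factors. This gives $R_x\in\bigwedge^2U(W)$.

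By Lemma 2.1, contracting $F$ with two functionals $c_\bullet(tx)$ and $c_\bullet(t'x)$ gives zero. Hence, by Proposition 1.2(a), the tame symbol along $x^\perp$ is $\sum_{t\in\mathbb Q_{>0}}\{R_{tx}\}$. We will show that each $R_x$ is a residue as in Theorem 1.4.

Let $\mathcal U$ be the quotient of $\mathfrak H_3$ by the level-$N$ Heisenberg group of the cusp $\tau_1=i\infty$. The projection $\mathrm{pr}:\mathcal U\to\mathfrak H_2$ is a punctured-disc bundle over a family of abelian surfaces. The map $\mathcal U\to\bar A$ extends across the zero section. Define $\vartheta:\mathcal S^-\to\mathcal S_2(W)$ by

$$(\vartheta\varphi)(v_2,v_3)=\sum_{t_2,t_3\in\mathbb Q}\varphi(x,\,v_2+t_2x,\,v_3+t_3x)\,q^{Q(x,t_2x,t_3x)}.$$

This is a Fourier–Jacobi term of the theta series of $\mathbb Qx$. It has weight $\frac12$ for the Jacobi group and is holomorphic along the zero section.

On $A$ we have $\eta\,d\tau=[F]+\bar\partial\beta$ for an invariant current $\beta$, where $[F]$ is the Gysin current. Choose an invariant cutoff $\psi$ that equals $1$ near the zero section. Take its support so close to the zero section that it meets only the components of $Z$ on which the first factor is the degenerating curve. Then

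$$\mathrm{pr}_*(\bar\partial\psi\wedge\vartheta[F])=\bar\partial\,\mathrm{pr}_*\bigl(\psi\,\vartheta\eta\,d\tau\pm\bar\partial\psi\wedge\vartheta\beta\bigr).$$

The left side takes the residue in $q_1$. It is therefore a nonzero multiple of the current defined by $R_x$ on the diagonal of $\mathfrak H_2$ and its translates. So $R_x$ is the residue of a meromorphic form $\Phi$ of weight $\frac32$, with simple poles along these divisors and no others.

The form $\chi_5\Phi$ is holomorphic. Its restriction to the diagonal is cuspidal, because $\frac13<\frac12$. So $\chi_5\Phi$ is a cusp form, and Theorem 1.4 gives $\{R_x\}=0$. $\square$

## 3. The regulator as a theta lift

### 3.1. A theta kernel of degree five

We transgress the Kudla–Millson form [KM], using its description as a Mathai–Quillen form ([MQ], [Ga2]).

For $x\in V_{\mathbb R}^3$, let $s=((x_i,w))_i$. This is a section of a rank-three bundle on $\mathbb D$, with connection $\nabla=d+\partial\log h$ and curvature $\Omega=\bar\partial\partial\log h$. Let $Y$ range over positive definite symmetric matrices, and $t$ over $[0,1]$. Put $s^*=hY\bar s$ and $\nabla_t=\nabla+tY^{-1}dY$. The derivatives of $s$ and $s^*$, and the curvature of $\nabla_t$, are

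$$a=\nabla s+tY^{-1}dY\,s,\qquad b=hY\,\overline{\nabla s}+(1-t)h\,dY\,\bar s,$$
$$R=\Omega+(t^2-t)(Y^{-1}dY)^2+dt\wedge Y^{-1}dY.$$

Write $\det(R+\epsilon\,a\wedge{}^tb)=\sum_j\epsilon^j\mathcal P_j$, and put $\mathcal P(a,b,R)=\sum_j\mathcal P_j/j!$. For diagonal $R$ this equals $\prod_i(a_i\wedge b_i+R_{ii})$. Define

$$\mathcal T_x=e^{-{}^ts^*s}\,\mathcal P(a,b,R),\qquad\Xi_x=\int_{t\in[0,1]}\mathcal T_x,\qquad\Theta(\varphi)=\sum_{x\in V^3}\varphi(g^{-1}x)\,q^{Q(x)}\,\Xi_x .$$

In $\Theta$ we set $Y=\operatorname{Im}\tau$ and replace $dY$ by $\bar\partial Y$. Here $(w,g)$ is a point of $X$.

**Lemma 3.1.** *The form $\Theta$ is closed for $\bar\partial_\tau+d_X$, and it has weight $2$ for $Sp_6(\mathbb Z)$.*

*Proof.* By the Bianchi identities, $d\mathcal T_x=0$ is a $GL_3$-invariant polynomial identity in $s,s^*,a,b,R$. It may therefore be checked for diagonal $R$, where it reduces to the immediate rank-one case.

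At $t=0$ every term of $\mathcal T_x$ contains three holomorphic differentials on $\mathbb D$, and at $t=1$ three antiholomorphic ones. Both restrictions vanish because $\dim\mathbb D=2$. So $\Xi_x$ is closed.

Now let $(\ ,\ )_w$ be the majorant at $w$, and take expectations for the Gaussian density $e^{-2\pi\operatorname{tr}((x,x)_wY)}$. Then

$$\mathbb E[hs_i\bar s_j]=(Y^{-1})_{ij},\qquad\mathbb E[h\nabla s_i\wedge\overline{\nabla s_j}]=-(Y^{-1})_{ij}\,\Omega,$$

and the remaining contractions vanish. Hence $\mathbb E[a\wedge{}^tb]=dt\wedge Y^{-1}dY-R$. So $\mathcal P(a,b,R)$ is the Wick ordering of

$$\mathcal P(a,\,b,\,dt\wedge Y^{-1}dY).\tag{3.1}$$

In other words, (3.1) is the polynomial representing $\mathcal T_x$ in the Fock model.

Let $J$ be the usual matrix factor of automorphy. The theta transformation law for Wick-ordered polynomials sends $\nabla s\mapsto J\nabla s$ and $s\mapsto\bar Js$. It acts in the same way on $\overline{\nabla s}$ and $\bar s$ respectively, and multiplies by $\det J\det\bar J$.

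Also $Y\mapsto{}^t\bar J^{-1}YJ^{-1}$ and $\bar\partial Y\mapsto{}^t\bar J^{-1}\bar\partial Y\bar J^{-1}$. So $a\mapsto Ja$ and $b\mapsto{}^t\bar J^{-1}b$, and (3.1) is multiplied by $\det J/\det\bar J$. The total factor is $(\det J)^2$. $\square$

### 3.2. Improving the decay

Replace $\bar\tau$ by an independent point $\tau^-$ of the lower half-space, so that $Y=(\tau-\tau^-)/2i$. The series $\Theta$ is holomorphic in $(\tau,\tau^-)$, so Lemma 3.1 persists. Every smooth equivariant choice $\tau^-(\tau)$ therefore gives a closed form of weight $2$.

For $\nu\in\mathbb Z^6$, let $\|\nu\|$ be the Hodge norm at $\tau$, and put $y(\tau)=\max_{\nu\ne0}\|\nu\|^{-2}$. Take a cutoff $\psi\ge0$ with small support and equal to $1$ near $0$. Set

$$\mathbf n(\tau)=\sum_{\nu\text{ primitive}}\psi(\|\nu\|)\,\frac{\nu\otimes\nu}{\|\nu\|^2}\ \in\ \operatorname{Sym}^2\mathbb R^6=\mathfrak{sp}_6(\mathbb R).$$

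For $u\ge0$, let $\Theta_u$ be the form given by $\tau^-=\exp(-2iu\mathbf n)\bar\tau$. On a Siegel set, the $\nu$ that occur lie in the standard Lagrangian, and $\|\nu\|^2={}^t\nu Y^{-1}\nu$. There $\Theta_u$ is simply $\Theta$ with $Y$ replaced by $Y+u\mathbf n$.

**Lemma 3.2.** *On $\mathcal S^-$, the form $\Theta_u$ and each of its derivatives are $O(y^Ce^{-\mu y})$ for some $C$, where*

$$\mu=\min_{0\ne v\in gL^\vee}\left(\tfrac\pi2(v,v)_w+uh|(v,w)|^2\right).$$

*Proof.* The term indexed by $x$ is a polynomial times $\exp(-\pi\operatorname{tr}((x,x)_wY)-uh\,{}^t\bar s\,\mathbf n\,s)$. Let $\nu$ be a shortest vector. For large $y$, both $Y$ and $\mathbf n$ are at least $y\,\nu\,{}^t\nu$. The vector $v=x\nu$ is nonzero by Lemma 2.1. Use half of the first summand in the exponent to sum over $x$, and the rest for the bound. $\square$

For $u=0$, the implied constants and $1/\mu$ have moderate growth on $X$. So for a cuspidal harmonic $2$-form $\omega$, the integral $\Theta(\omega)=\int_X\Theta\wedge\omega$ is a rapidly decreasing closed $(0,3)$-form. By [Ha] it defines a class in $\mathcal C'$.

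### 3.3. The regulator formula

**Theorem 3.3.** *There is $c_0\in\mathbb Q^\times$ with the following property. For all rational $\eta\in\mathcal C$, and all cuspidal harmonic $\omega$ orthogonal to the special curves,*

$$\int_Xr(\alpha(\eta))\wedge\omega=c_0\,\langle\eta,\Theta(\omega)\rangle.$$

*Proof.* The form $\langle\eta,\Theta\rangle$ is a closed $2$-form of moderate growth on $X$. By the hypothesis on $\omega$, it suffices to compare it with $r\{F\}$ on $2$-cycles $\gamma$ that avoid finitely many special curves.

The identity $\eta\,d\tau=[F]+\bar\partial\beta$ holds on $\bar A$ for a current $\beta$ of finite order, once we allow poles of some finite order along the boundary. So there is $\mu_0$ such that $\beta$ can be tested on any form whose derivatives are $O(y^Ce^{-\mu_0y})$.

Let $\gamma$ avoid the curves $v^\perp$ with $v\in gL^\vee$ and $Q(v)\le\mu_0$. For large $u$, the constant $\mu$ of Lemma 3.2 is then at least $\mu_0$ along $\gamma$. The same lemma justifies Stokes's theorem for the homotopy from $\Theta_0$ to $\Theta_u$. Hence

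$$\int_\gamma\langle\eta,\Theta\rangle=\int_\gamma\langle\eta,\Theta_u\rangle=\pm\int_\gamma\int_ZF\,\Theta_u\wedge d\tau_1\,d\tau_2\,d\tau_3 .$$

On $\mathfrak H_1^3$ the matrix $\mathbf n$ is diagonal, by equivariance under sign changes. A linear homotopy, which preserves the estimate, makes its $i$-th entry a function of $\operatorname{Im}\tau_i$ alone on the fundamental domain.

Now $\mathcal T_x$ is a product of three rank-one forms. Let $y_i$ be the $i$-th diagonal entry of $Y+u\mathbf n$, and put $g_i=e^{-hy_i|s_i|^2}$. The $dy_i$-part of the $i$-th factor is

$$\bigl(d(tg_i)-\partial g_i\bigr)\wedge dy_i/y_i .$$

Integrate this against an input $F_i$. High in the cusp, integration over $\operatorname{Re}\tau_i$ leaves $\sum_xc_{F_i}(x)\int g_i\,dy_i/y_i$, which is unaffected by our reparametrization of $y_i$. So we recover the integral (1.1).

With $G_i=\log|\Psi_{F_i}|^2$, the integral over $Z$ is thus a fixed nonzero rational multiple of the sum, over the terms of $F$, of

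$$\int_{t\in[0,1]}\ \bigwedge_{i=1}^3\bigl(G_i\,dt+t\,\bar\partial G_i-(1-t)\,\partial G_i\bigr).$$

Since $\int_0^1t^2dt=\frac13$ and $\int_0^1t(1-t)\,dt=\frac16$, this is twice the form (0.1). $\square$

## 4. Regulator periods and the Asai $L$-value

Fix $E\subset\mathbb C$. Under the hypotheses of Theorem 0.1, the Galois representation $\mathrm{As}\,\Pi$ stays irreducible on every open subgroup. So it has no self-twist and no Tate classes. In particular $B^+$ is orthogonal to the special curves [HLR].

Let $\iota$ be complex conjugation in one of the two variables on $S(\mathbb C)$. It is an orientation-reversing involution, so

$$[\omega,\omega']=\int_{S(\mathbb C)}\omega\wedge\iota^*\omega'$$

is a nondegenerate *alternating* $E$-valued form on $B^+$. Sending a plane to its orthogonal complement gives a diffeomorphism $X(\mathbb C)\to X'(\mathbb C)$ that covers $\iota$.

### 4.1. A representation of $O(V)$

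Let $\varepsilon\in O(V)(\mathbb Q)$ be the reflection $z\mapsto-z^c$ in the off-diagonal entry. It fixes the generic character $z\mapsto e(\operatorname{tr}(z/\sqrt D))$ of the upper unipotent subgroup of $H$. For each prime $\ell$, exactly one constituent $\varpi^0_\ell$ of $\Pi_\ell|_H$ is generic for this character.

Define a representation $\varpi_\ell$ of $O(V_\ell)$ as follows. If the representation induced from $\varpi_\ell^0$ is irreducible, take it. Otherwise take the extension of $\varpi^0_\ell$ on whose Whittaker functional $\varepsilon$ acts by $+1$, or by $-1$ when $\ell=p$.

The newvector has a nonzero image $v$ in $\varpi_f=\bigotimes\varpi_\ell$, and $v$ transforms by $\det$ under $O(L^0_p)$. An automorphism of $\mathbb C$ changes the generic character only through $\operatorname{diag}(\hat{\mathbb Z}^\times,1)\subset H(\mathbb A_f)$, which commutes with $\varepsilon$. So $(\varpi_f,v)$ is defined over $E$, and its conjugates are the pairs attached to the $\Pi^\sigma$.

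Let $\Sigma$ be the set of primes dividing $2pD\,\mathrm N\mathfrak n$, and take $m$ supported on $\Sigma$. The coefficients of $\omega\in B^+_{\mathbb C}$ in an invariant coframe are cusp forms $f$ on $H(\mathbb A)$. Extend each $f$ to $O(V)(\mathbb Q)H(\mathbb A)\prod_{\ell\notin\Sigma}O(L^0_\ell)$ by invariance, and then to $O(V)(\mathbb A)$ by zero.

The form $\Theta(\omega)$ is a theta lift of these functions. Let $\Theta_\varpi(\omega)$ be the same lift of their $\varpi_f$-components. Since $\Pi$ has no self-twist and $\Pi^c$ is not a twist of $\Pi$, the matrix coefficients of these components are products of local ones.

By the proof of Lemma 2.1, $\varpi_p$ does not occur in the theta correspondence with $Sp_4$. Every $\varpi_\ell$ does occur with $Sp_6$. Indeed the first-occurrence ranks of $\varpi_\ell$ and $\varpi_\ell\otimes\det$ add up to $4$ [SZ], and neither is $0$.

### 4.2. The inner product

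Put $\mathcal L=\sqrt D\,\pi^{-2}L(\mathrm{As}\,\Pi,3)$.

**Proposition 4.1.** *For $m$ sufficiently divisible there is $t_0\in E^\times$ such that, for all $\omega,\omega'\in B^+_{\mathbb C}$,*

$$\langle\Theta_\varpi(\omega),\Theta'_\varpi(\omega')\rangle=t_0\,\mathcal L\,[\omega,\omega'].$$

*The same holds if one subscript $\varpi$ is dropped. For $\Pi^\sigma$ the constant is $\sigma(t_0)$.*

*Proof.* We use [GQT, Thms. 1.2 and 1.3]. Suppose a cuspidal representation of $O(V)$ has zero lift to $Sp_4$. Then its lift to $Sp_6$ is cuspidal, and

$$\int_{[Sp_6]}\theta(\phi,f)\,\overline{\theta(\phi',f')}=\int_{O(V)(\mathbb A)}(g\phi,\phi')\,(gf,f')\,dg.\tag{4.1}$$

Here $[Sp_6]$ has volume $1$, and $V(\mathbb A)^3$ has the self-dual measure. The lift is nonzero if all local lifts are nonzero and the standard $L$-function is nonzero at $2$.

In our case that $L$-value is $L(\mathrm{As}\,\Pi,3)$. The right side of (4.1) converges absolutely, because $\Pi$ is tempered [Bl]. The claim about dropping a subscript is clear from (4.1).

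*The real place.* Work at a base point, with $Y=1$. Scale $s$, and its analogue $s'$ for the positive plane, to have variance one. There is a unitary coframe $\xi_1,\xi_2$ on $\mathbb D^+\cong\mathfrak H_1^2$ with

$$\nabla s=s'\xi_1+\bar s'\xi_2,\qquad\nabla s'=s\bar\xi_1+\bar s\xi_2 .$$

The forms in $B^+$ involve only $\xi_1\xi_2$, $\xi_1\bar\xi_2$ and their conjugates. Write $\Upsilon=dY$. By (3.1), the coefficient of $\xi_1\xi_2$ in $\Xi$ and that of $\bar\xi_1\bar\xi_2$ in $\Xi'$ are nonzero rational multiples of the Fock polynomials

$$\det\bigl(\Upsilon(s'\times\bar s'),\,\Upsilon\bar s,\,\Upsilon\bar s\bigr),\qquad{}^t(s\times\Upsilon s')\,\Upsilon\,(s\times\Upsilon\bar s').\tag{4.2}$$

By $SL_3$-invariance, these depend only on the cubics $(s'\times\bar s')\bar s^2$ and $(s'\times\bar s')s^2$. Take $s'$ and $\bar s'$ to be the first two standard basis vectors, and $s=\bar s$ the third. The polynomials (4.2) become $6\Upsilon_{13}\Upsilon_{23}\Upsilon_{33}$ and $-3\Upsilon_{11}\Upsilon_{12}\Upsilon_{22}$. So they lie in the two mutually dual irreducible summands of $\bigwedge^3\operatorname{Sym}^2\mathbb C^3$, and their contraction is a nonzero rational number.

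Both $\Xi$ and $\Xi'$ are invariant under $w\mapsto\bar w$, as the substitution $t\mapsto1-t$ shows. The anti-isometry that exchanges the two definite planes swaps $\Xi$ with $\Xi'$, and $\xi_1\xi_2$ with $\bar\xi_1\xi_2$. It introduces two signs, which cancel: $3$-forms in $\Upsilon$ anticommute, and the orientation of $\mathbb D$ is reversed. Hence, on all four relevant components, the contraction of $\Xi$ with $\Xi'$ is one nonzero rational multiple of the wedge pairing.

Now let $g$ consist of two commuting boosts of lengths $t_1,t_2$, and put $c_i=\cosh t_i$. The polynomials (4.2) are killed by all contractions of a positive variable with a negative one, again by $SL_3$-invariance. So in their matrix coefficient, $g$ acts by $(c_1c_2)^{-3}$ times the scaling of the $i$-th pair of variables by $c_i^{-1}$. This gives

$$(c_1+c_2)^2\big/4(c_1c_2)^6 .$$

The matrix coefficient of the weight $(2,2)$ vector is $4/(c_1+c_2)^2$. Normalize Haar measure by the square of the Chern form of $\mathbb D$. The real factor of (4.1) is then a nonzero rational multiple of

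$$\int_{t_1>|t_2|}\frac{c_1^2-c_2^2}{(c_1c_2)^6}\,dt_1dt_2=\int_{1>z_1>|z_2|}(z_1^2-z_2^2)(1-z_1^2)(1-z_2^2)\,dz_1dz_2\ \in\ \mathbb Q_{>0}.$$

*The finite places.* The primes outside $\Sigma$ contribute $L^\Sigma(\mathrm{As}\,\Pi,3)/\zeta^\Sigma(4)\zeta^\Sigma(6)$ [PSR]. The self-dual volume of $\hat L^3$ lies in $\sqrt D\,\mathbb Q^\times$.

Apart from this volume, each $\ell\in\Sigma$ contributes a local doubling integral, summed over dual bases of $\mathcal S^-$. This integral is the value, at a point of convergence, of a power series that is a rational function over $E$ [PSR]. So it lies in $E$, compatibly with $\sigma$.

The lift of $\varpi$ is nonzero, and so is the real factor computed above. Hence, for $m$ sufficiently divisible, some element of $\mathcal S^-$ gives a nonzero lift of $f$. Applying (4.1) to a sum of Petersson norms shows that the factors at $\Sigma$ are then nonzero.

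*The power of $\pi$.* Siegel's volume of $A$ lies in $\pi^6\mathbb Q$. The form $\xi_1\bar\xi_1\xi_2\bar\xi_2$ is a rational multiple of $\pi^2$ times our Haar measure. It enters once in each of $\Theta(\omega)$, $\Theta'(\omega')$ and $[\omega,\omega']$. Finally $\zeta(4)\zeta(6)\in\pi^{10}\mathbb Q$. The total is $\pi^{6+2+2-2-10}=\pi^{-2}$. $\square$

### 4.3. Rationality of the theta lifts

Let $\mathcal H$ be the limit over $N$ of the images of $H^3(\bar A,K\otimes\lambda^{-2})\to H^3(\bar A,\lambda^2)$. The pairing $\langle\ ,\ \rangle$ factors through the corresponding quotients $\mathcal C_!$ and $\mathcal C'_!$ of $\mathcal C$ and $\mathcal C'$.

**Proposition 4.2.** *The plane $\Theta_\varpi(B^+_{\mathbb C})\subset\mathcal C'_!$ is defined over $E$. Its conjugate by $\sigma$ is the plane attached to $\Pi^\sigma$. The same holds for $\Theta'_\varpi$.*

*Proof.* Let $\mathcal N$ be the space of maps $\mathcal S_3(V)\otimes\varpi_f\to\mathcal H$ that are $Sp_6(\mathbb A_f)$-equivariant and $O(V)(\mathbb A_f)$-invariant. Its formation commutes with $\mathrm{Aut}(\mathbb C)$.

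By Proposition 4.1, the theta lifts give a two-dimensional subspace of $\mathcal N$. Our plane is its restriction to $\mathcal S^-\otimes v$. So it suffices to prove that $\dim\mathcal N\le2$.

Let $\varrho_f$ be the theta lift of $\varpi_f$, which is irreducible by Howe duality [GT]. The representation $\varpi_p$ is supported on a unitary character of $GL_1$ and the character $\det$ of the anisotropic $O(2)$. The latter first occurs with $Sp_4$. By [Ku], the supercuspidal support of the big theta lift of $\varpi_p$ is therefore unitary. A residual representation cannot have such a local component.

By [Ha], $\mathcal H$ is represented by square-integrable harmonic automorphic forms, and the cuspidal ones inject. So every element of $\mathcal N$ takes values in the cuspidal part, and

$$\dim\mathcal N\le\sum_\varrho\dim\operatorname{Hom}_{U(3)}(\kappa,\varrho_\infty).$$

Here $\varrho$ runs, with multiplicity, over the cuspidal representations with finite part $\varrho_f$. The representation $\kappa$ is the $U(3)$-type of $(0,3)$-forms of weight $2$, with highest weights $(1,1,-2)$ and $(2,-1,-1)$.

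Twist the partial standard $L$-function of such a $\varrho$ by the character of $k$. The result is $\zeta(s-1)\zeta(s)\zeta(s+1)L(\mathrm{As}\,\Pi,s+1)$, up to finitely many factors, and it has a pole at $s=2$. By [KR, Thm. 7.2.5], $\varrho$ has a nonzero lift to some four-dimensional space of discriminant $D$.

At a finite place, the first-occurrence dimensions of $\varrho_\ell$ in the two Witt towers add up to $16$ [SZ]. So this space agrees with $V$ at all finite places. By the product formula it is $V$.

The lift is cuspidal, since the Satake parameters of $\varrho$ exclude a lift to a binary space. Thus $\varrho$ is the theta lift of a cuspidal representation $\varpi_f\otimes\varpi_\infty$.

The restriction of this representation to $H(\mathbb A)$ comes from cuspidal representations of $GL_2(\mathbb A_k)$ with the same Asai parameters as $\Pi$. These are twists of $\Pi$ or $\Pi^c$ [Kr]. The twisting character is trivial on $\mathbb A_{\mathbb Q}^\times$, because $\mathrm{As}\,\Pi$ has no self-twist.

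So only a constituent of $\Pi|_H$ with finite part $\bigotimes\varpi_\ell^0$ occurs, together with its $\varepsilon$-conjugate. Hence $\varpi_f\otimes\varpi_\infty$ has multiplicity one. Moreover $\varpi_\infty$ is one of the four extensions to $O(2,2)$ of the two discrete series in $\Pi_\infty|_H$.

Write $[2]$ for the weight-two representation of $O(2)$. The four extensions contain, respectively, the $O(2)\times O(2)$-types

$$\det\otimes[2],\qquad[2]\otimes\det,\qquad1\otimes[2],\qquad[2]\otimes1.$$

Each contains its own type once and none of the other three. None has an $SO(2)\times SO(2)$-fixed vector.

By [Ho], the $\kappa$-isotypic part of the Fock space is generated over $\mathfrak o(2,2)$ by its harmonics. These have types $\det\otimes([2]\oplus1)$ and $([2]\oplus1)\otimes\det$. So the first two extensions contribute at most $1$ each to the sum, and the other two contribute $0$. $\square$

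### 4.4. Proof of Theorem 0.1

By Propositions 4.1 and 4.2 we can choose $E$-rational classes $\eta\in\mathcal C$ and $\eta'\in\mathcal C'$ with $\langle\eta',\eta\rangle=1$, whose images in $\mathcal C_!$ and $\mathcal C'_!$ have the form $\Theta'_\varpi(\omega')$ and $\Theta_\varpi(\omega)$. Then

$$t_0\,\mathcal L\,[\omega,\omega']=1.$$

Apply Theorem 2.3, extended $E$-linearly, to $\eta$ on $X$ and to $\eta'$ on $X'$. Push the results forward to classes $\alpha_1,\alpha_2\in H^3_{\mathcal M}(S,\mathbb Q(3))\otimes E$. Theorem 3.3 and Proposition 4.1 give

$$\int r(\alpha_1)\wedge\omega_j=\pm c_0\,t_0\mathcal L\,[\omega_j,\omega'],\qquad\int r(\alpha_2)\wedge\omega_j=\pm c_0'\,t_0\mathcal L\,[\omega,\omega_j].$$

Since $[\ ,\ ]$ is an alternating form on a plane, the determinant is

$$\pm c_0c_0'\,(t_0\mathcal L)^2\,[\omega,\omega']\,[\omega_1,\omega_2]=\pm c_0c_0'\,t_0\,[\omega_1,\omega_2]\,\mathcal L .$$

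The coefficient of $\mathcal L$ lies in $E^\times$, and we divide $\alpha_1$ by it. By the equivariance in Propositions 4.1 and 4.2, the same calculation applies to $\sigma\eta$ and $\sigma\eta'$ for every $\sigma$.

Finally, each element of $E$ acts on $B^+$ as a self-adjoint rational Hecke operator. Replacing the coefficients of $\alpha_1,\alpha_2$ by these operators gives classes in $H^3_{\mathcal M}(S,\mathbb Q(3))$ with the same periods against all the $\sigma\omega_j$. $\square$
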